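\documentclass[11pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lmax}{\lambda_{\max}}
\newcommand{\lmin}{\lambda_{\min}}
\newcommand{\gb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\DeclareMathOperator{\Stab}{Stab}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\begin{document}

\title{Explicit Large Sets of Subspace Designs\\ of Every Strength via Rank-Metric Codes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper gives a deterministic construction of large sets of subspace designs
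for every strength $t$ and every finite field $\F_q$. A large set is a partition
of all $k$-dimensional subspaces of $\F_q^n$ into $t$-designs of a common index
$\lambda$. For $t\geq 3$, the existence of large sets was known through a
probabilistic argument that does not yield an efficient construction. The
construction given here applies whenever $\lambda$ satisfies the necessary
divisibility conditions and $\lambda\geq q^{33tn}$. It also allows the designs
to have different prescribed indices. Any one of the designs can be listed in
time polynomial in its size, and the design containing a given subspace can be
found in time $q^{O(tn)}$. In particular, whenever $k$ and $n-k$ are at least
$70t$, it produces a large set whose designs have fewer than $q^{35tn}$ blocks.
For $k\leq n/2$, this size is optimal up to the constant in the exponent. The
main tool is a nested family of maximum rank distance (MRD) codes acting on the
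set of subspaces.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Subspace designs are the analogs of combinatorial designs in which sets are
replaced by vector spaces over a finite field. A $t$-$(n,k,\lambda)_q$
\emph{design} is a set of $k$-dimensional subspaces of $\F_q^n$, called
\emph{blocks}, such that every $t$-dimensional subspace lies in exactly
$\lambda$ blocks. The notion goes back to Cameron~\cite{Cam74} and
Delsarte~\cite{Del76}, and interest in it was renewed by the use of subspace
codes in network coding~\cite{KK08}. A \emph{large set} is a partition of all
the $k$-dimensional subspaces into $N\geq 2$ such designs.

For ordinary designs, Teirlinck~\cite{Tei87} constructed large sets of every
strength $t$. Progress over finite fields has been slower. Thomas~\cite{Tho87}
found the first nontrivial $2$-designs, and a $3$-design was later found by
computer~\cite{BKL05}. The first large sets of $2$-designs also came from a
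computer search~\cite{BKOW14}. They were extended to infinite families for a few
small values of $q$ by recursive constructions~\cite{BKKL17,KLW18}.

The results available for general $t$ are probabilistic. Fazeli, Lovett and
Vardy~\cite{FLV14} used the method of Kuperberg, Lovett and Peled~\cite{KLP17}
to show that nontrivial designs exist for all $t$ and $q$, and they left an
efficient construction as an open problem. Keevash, Sah and
Sawhney~\cite{KSS22} proved that, for fixed $q,t,k,\lambda$ and large $n$, the
divisibility conditions suffice for a design to exist. For large sets, Bao and
Ji~\cite{BJ22} proved existence for all $t$ and $q$, when $k$ is large in terms
of $t$ and $n$ is large in terms of $k$. Their proof follows Lovett, Rao and
Vardy~\cite{LRV20} and shows that a random partition succeeds with a tiny
positive probability. To the best of our knowledge, no explicit large set with
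$t\geq 3$ has been given over any finite field.

In this paper, we construct large sets for all $t$ and $q$. We obtain every
index $\lambda\geq q^{33tn}$ that the divisibility conditions permit, and $n$
need not be large compared with $k$. A large set has about $q^{k(n-k)}$ blocks
in total, which can be far more than any one of its designs has. We therefore
ask for two forms of access to it:
\begin{enumerate}
\item \emph{Listing:} given $c$, output the $c$th design. This takes time
$\lambda q^{O(tn)}$.
\item \emph{Locating:} given a block, output the number of the design that
contains it. This takes time $q^{O(tn)}$.
\end{enumerate}
Both algorithms are deterministic, and the constants in the exponents are
absolute.

Our starting point is a property of MRD codes. Etzion and
Silberstein~\cite{ES13} showed that a lifted MRD code forms a transversal design
of subspaces. All cosets of such a code cover the $t$-dimensional subspaces in
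the same way, so they are interchangeable. Splitting a set of blocks into parts
with equal coverage is also the principle behind the recursions
of~\cite{BKKL17}. Two obstacles prevent this from giving a large set directly:
\begin{enumerate}
\item \emph{Scarcity:} the set of blocks decomposes into cells, and some cells
contain too few cosets to give one to each design.
\item \emph{Divisibility:} the number of cosets in a cell is a power of $q$,
whereas the number of designs in a large set is always coprime to $q$.
\end{enumerate}

We overcome both obstacles by distributing the cosets as evenly as possible and
then correcting the error. The correction uses \emph{switches}, which are pairs
of small sets of blocks whose coverages differ by exactly the coverage of one
coset. Reserving such configurations in advance is the idea of absorption in
design theory~\cite{Kee14,KSS22}. Here every design needs its own switches, and
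the blocks that are not reserved must still split into cosets. We achieve this
by constructing a single switch for each kind of coset and translating it by an
MRD code of high rate. The translations that fix a block of a switch have low
rank, so the minimum distance of the code keeps all the translates disjoint.

The construction does not reach small indices. Its hypothesis forces
$\min\{k,n-k\}>33t$, and we have not tried to optimize this constant.

Section~\ref{sec:prelim} fixes the notation and collects the facts that we need
about rank-metric codes and signed designs. In Section~\ref{sec:packets}, we
partition the blocks into small interchangeable packets and construct the
switches. Section~\ref{sec:large} assembles the large sets, proves the main
theorem and discusses its optimality. Section~\ref{sec:conclusion} closes with
some open questions.

\section{Preliminaries}
\label{sec:prelim}

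\subsection{Designs and large sets}
\label{subsec:model}

Let $1\leq t<k<n$, and let $V=\F_q^n$ be a space of row vectors. A \emph{block}
is a $k$-dimensional subspace of $V$, and $\cT$ is the set of $t$-dimensional
subspaces. The Gaussian coefficient $\gb{a}{b}$ is the number of
$b$-dimensional subspaces of $\F_q^a$. We use the standard estimates
$q^{b(a-b)}\leq\gb{a}{b}\leq\min\{4q^{b(a-b)},q^{ab}\}$.

A \emph{signed set} $E$ is an integer combination of blocks, and $\|E\|$ is the
sum of the absolute values of its coefficients. The \emph{coverage}
$\varphi(K)\in\Z^{\cT}$ of a block $K$ has entry $1$ at each $T\subseteq K$ and
entry $0$ elsewhere. We extend $\varphi$ linearly to signed sets. A design of
index $\lambda$ is then a set $\cD$ of blocks, without repetitions, such that
$\varphi(\cD)=\lambda\one$. The set of all blocks is a design of index
$\lmax=\gb{n-t}{k-t}$. Note that $\lmax\equiv 1\pmod q$.

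Counting the blocks through an $i$-dimensional subspace shows that the index of
a design satisfies
\begin{equation}
\label{eq:div}
\gb{k-i}{t-i}\ \text{ divides }\ \lambda\gb{n-i}{t-i},\qquad 0\leq i\leq t.
\end{equation}
We call such an integer $\lambda$ \emph{admissible}. The admissible integers are
the multiples of a least positive one, $\lmin$. The product
$\prod_{j=0}^{t-1}(q^{k-j}-1)$ is divisible by every $\gb{k-i}{t-i}$, and hence
$\lmin<q^{tk}$. A large set of index $\lambda$ can exist only if $\lambda$ is an
admissible divisor of $\lmax$.

We solve a more general problem. We are given admissible integers
\begin{equation}
\label{eq:hyp}
\lambda_1,\ldots,\lambda_N\geq q^{33tn},\qquad
\lambda_1+\cdots+\lambda_N=\lmax,\qquad N\geq 2,
\end{equation}
and we want to partition the blocks into designs with these indices. The
algorithms access the indices through $N$ and the partial sums
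$\sigma_c=\lambda_1+\cdots+\lambda_c$, where $\sigma_0=0$. For a large set,
$\sigma_c=c\lambda$.

From now on we assume~\eqref{eq:hyp} and write
\[
m=n-k,\qquad h=\min\{k,m\},\qquad w=\max\{k,m\},\qquad Q=q^{tn}.
\]
Since $q^{33t(h+w)}\leq\lmax\leq q^{hw+2}$, we have
\begin{equation}
\label{eq:range}
h>33t,\qquad n>66t,\qquad Q>2^{66}.
\end{equation}
We also have $|\cT|\leq Q$. A computation is called \emph{efficient} if it is
deterministic and takes $Q^{O(1)}$ bit operations.

\subsection{Rank-metric codes}
\label{subsec:rank}

We view a matrix $g\in\F_q^{a\times b}$ as the map $x\mapsto xg$. The MRD codes
of Delsarte, Gabidulin and Roth~\cite{Del78,Gab85,Rot91} form a chain of
$\F_q$-linear spaces
$\cC_0\subset\cC_1\subset\cdots\subset\cC_{\min\{a,b\}}=\F_q^{a\times b}$, with
$\dim\cC_i=i\max\{a,b\}$ and with the following properties.
\begin{itemize}
\item[(G1)] Every nonzero element of $\cC_i$ has rank at least
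$\min\{a,b\}-i+1$.
\item[(G2)] For every subspace $R\subseteq\F_q^a$ of dimension at most $i$,
restriction to $R$ maps $\cC_i$ onto $\mathrm{Hom}(R,\F_q^b)$.
\end{itemize}
For $a\leq b$, embed $\F_q^a$ in $\F_{q^b}$ and let $\cC_i$ consist of the maps
$x\mapsto\sum_{j<i}\beta_jx^{q^j}$ with $\beta_j\in\F_{q^b}$. Counting roots
gives (G1), and interpolation gives (G2). For $a>b$, take transposes. Property
(G2) survives transposition, since it says that no nonzero matrix of rank at
most $i$ is orthogonal to $\cC_i$.

\subsubsection{Cosets and Trades}
Let $\pi:V\to\F_q^a$ and $\iota:\F_q^b\to V$ be linear maps with
$\pi\circ\iota=0$. The additive group $\F_q^{a\times b}$ acts on $V$ by the
invertible linear maps
\begin{equation}
\label{eq:action}
v\longmapsto v+\iota(\pi(v)g).
\end{equation}
We write $gK$ for the image of a subspace $K$. The next lemma is a form of the
transversal design property of lifted MRD codes~\cite{ES13}.

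\begin{lemma}
\label{lm:coset}
Let $t\leq\min\{a,b\}$. For every block $K$ and every $g_0\in\F_q^{a\times b}$,
\[
\sum_{g\in g_0+\cC_t}\varphi(gK)=\frac{|\cC_t|}{q^{ab}}
\sum_{g\in\F_q^{a\times b}}\varphi(gK).
\]
\end{lemma}

\begin{proof}
Fix $T\in\cT$. We have $T\subseteq gK$ if and only if $(-g)T\subseteq K$. This
condition depends only on the restriction of $g$ to $\pi(T)$. By (G2), that
restriction is uniformly distributed when $g$ is uniform in $g_0+\cC_t$, just as
it is when $g$ is uniform in $\F_q^{a\times b}$.
\end{proof}

Now take $a=b=s>t$, and fix $g_0\in\cC_{t+1}\setminus\cC_t$. Put
$\Gamma_s^+=g_0+\cC_t$, $\Gamma_s^-=\cC_t\setminus\{0\}$ and
$\Gamma_s=\Gamma_s^+\cup\Gamma_s^-$. Applying Lemma~\ref{lm:coset} to the cosets
$\cC_t$ and $g_0+\cC_t$ gives the \emph{trade}
\begin{equation}
\label{eq:trade}
\varphi(K)=\sum_{g\in\Gamma_s^+}\varphi(gK)-\sum_{g\in\Gamma_s^-}\varphi(gK).
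\end{equation}
Here $|\Gamma_s|<2q^{ts}$. By (G1), every element of $\Gamma_s$ has rank at
least $s-t$, and so does every difference of two distinct elements.

\begin{example}
Let $q=2$, $t=1$, $s=2$ and $V=\F_2^2\oplus\F_2^2$. Let
$K=\F_2^2\oplus 0$, so that $gK=\{(x,xg):x\in\F_2^2\}$. The code $\cC_1$ is a
copy of $\F_4$. The four blocks $gK$ with $g\in\cC_1$ partition the twelve
vectors $(x,y)$ with $x\neq0$, and so do the four blocks with $g\in g_0+\cC_1$.
Thus~\eqref{eq:trade} expresses $\varphi(K)$ through seven other blocks.
\end{example}

\subsection{Signed designs}
\label{subsec:signed}

We use the following theorem of Ray-Chaudhuri and Singhi. It is the $q$-analog
of the theorem of Graver and Jurkat~\cite{GJ73} and Wilson~\cite{Wil73}.

\begin{theorem}[\cite{RS89}]
\label{thm:signed}
Let $t\leq k\leq n-t$. If $\lambda$ satisfies~\eqref{eq:div}, then there is a
signed set $E$ with $\varphi(E)=\lambda\one$.
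\end{theorem}

We need only the existence of $E$, and no bound on its size. We also need to
isolate a single element of $\cT$. This property is called local decodability
in~\cite{KLP17,FLV14}. We give a closed formula, because we need bounds of the
form $Q^{O(1)}$ for all $k$. Let $\delta_T$ be the unit vector at $T\in\cT$.

\begin{lemma}
\label{lm:decode}
Let $M=q^{t(k-1)}\prod_{i=0}^{t-1}(q^{k-i}-1)$, so that $M\leq Q^2$. For each
$T\in\cT$, one can efficiently find a signed set $D_T$ with
$\varphi(D_T)=M\delta_T$ and $\|D_T\|\leq Q^2$.
\end{lemma}

\begin{proof}
Write $\langle r\rangle=\prod_{i=1}^r(q^i-1)$. For $0\leq j\leq t$, define the
integer
\[
c_j=(-1)^j\,q^{\binom j2+t(k-1)-j(k-t+j-1)}\,
\frac{\langle t-j\rangle\,\langle k-t+j-1\rangle}{\langle k-t-1\rangle}.
\]
Choose a subspace $X\supseteq T$ of dimension $k+t$. Let $D_T$ give the
coefficient $c_j$ to each block $K\subseteq X$ with $\dim(K\cap T)=t-j$, and the
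coefficient $0$ to all other blocks. We have
$|c_j|\leq q^{t(k-1)+(t-j)(t-j+1)/2}\leq Q$, and $X$ contains at most $Q$
blocks. Hence $\|D_T\|\leq Q^2$.

The entry of $\varphi(D_T)$ at $T$ is $c_0\gb kt=M$, and the entries at
subspaces not contained in $X$ are zero. Let $T'\subseteq X$ with
$\dim(T\cap T')=t-a$, where $a\geq1$. A block $K$ with
$T'\subseteq K\subseteq X$ corresponds to its annihilator, which is a
$t$-dimensional subspace of the $k$-dimensional space $(X/T')^*$. We have
$\dim(K\cap T)=t-j$ exactly when the restriction of this annihilator to the
$a$-dimensional space $(T+T')/T'$ has dimension $j$. The number of such $K$ is
therefore
\[
\gb aj\gb{k-a}{t-j}q^{j(k-a-t+j)}.
\]
Multiplying by $c_j$ and summing, we find that the entry at $T'$ is
\[
q^{t(k-1)}\frac{\langle k-a\rangle}{\langle k-t-1\rangle}
\sum_{j=0}^a(-1)^jq^{\binom j2}\gb aj
\prod_{i=1}^{a-1}\bigl(q^{k-t-i}-q^{-j}\bigr).
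\]
The product is a polynomial of degree $a-1$ in $q^{-j}$. By the $q$-binomial
theorem,
$\sum_j(-1)^jq^{\binom j2}\gb ajz^j=\prod_{i=0}^{a-1}(1-q^iz)$, which vanishes
at $z=1,q^{-1},\ldots,q^{-(a-1)}$. So the entry at $T'$ is zero.
\end{proof}

\section{Packets and Switches}
\label{sec:packets}

This section prepares the two ingredients of the construction. We first single
out the blocks on which MRD codes act freely. We then partition all the blocks
into packets. Finally, we construct a switch for each type of packet.

\subsection{Generic blocks}
\label{subsec:generic}

Write $V=\F_q^k\oplus\F_q^m$ and $V_1=0\oplus\F_q^m$. The group
$U=\F_q^{k\times m}$ acts on $V$ by $(x,y)\mapsto(x,y+xg)$, which is a case
of~\eqref{eq:action}. It also permutes the coordinates of $\Z^{\cT}$, and
$\varphi(gE)=g\varphi(E)$. We call a vector in $\Z^{\cT}$ \emph{invariant} if it
is fixed by $U$.

For a block $K$, let $S=K\cap V_1$ and let $H$ be the projection of $K$ to
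$\F_q^k$. We call $j=\dim S$ the \emph{defect} of $K$. Then $\dim H=k-j$, and
\[
K=\{(x,y):x\in H,\ y\in xf+S\}
\]
for some $f\in U$, where $S$ is regarded as a subspace of $\F_q^m$. Hence the
$U$-orbit of $K$ consists of the $q^{(k-j)(m-j)}$ blocks with the same pair
$(S,H)$, and $\Stab(K)=\{g\in U:Hg\subseteq S\}$.

A block is \emph{generic} if its defect is at most $t$. The generic blocks form
at most $q^{tm}q^{tk}=Q$ orbits of $U$. For a generic block $K$,
\begin{equation}
\label{eq:stab}
|\Stab(K)|\leq Q,\qquad
\text{and every element of }\Stab(K)\text{ has rank at most }2t.
\end{equation}

We use three of the codes in the chain for $k\times m$ matrices:
\[
\cA=\cC_t\ \subseteq\ \cB=\cC_{13t}\ \subseteq\ \cG=\cC_{h-20t}.
\]
They satisfy $|\cA|\leq Q$ and $|\cB|\geq Q^{6.5}$. By (G1), every nonzero
element of $\cG$ has rank greater than $20t$. In particular, $\cG$ acts freely
on the generic blocks.

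\begin{lemma}
\label{lm:generic}
For every block $K$, one can efficiently find a signed set $E$ of generic blocks
with $\varphi(E)=\varphi(K)$ and $\|E\|\leq Q$.
\end{lemma}

\begin{proof}
We may assume that $K$ has defect $j>t$. Write $K=K_0\oplus S$. The space
$K+V_1=K_0\oplus V_1$ has codimension $j$. Let $X$ be a complement to it. Let
$\pi$ be a projection of $V$ onto $S\cong\F_q^j$ that vanishes on $K_0\oplus X$,
and let $\iota$ be the inclusion of $X\cong\F_q^j$. For the
action~\eqref{eq:action} defined by these maps,
\[
gK=K_0\oplus\{v+\iota(vg):v\in S\},
\]
and therefore $gK\cap V_1=\ker g$. Every $g\in\Gamma_j$ has a kernel of
dimension at most $t$. So the trade~\eqref{eq:trade} with $s=j$ uses only
generic blocks. Since $j\leq n/2$, it uses fewer than $2q^{tj}\leq Q$ of them.
\end{proof}

\subsection{Partition into packets}
\label{subsec:partition}

The blocks that are not generic are grouped by the pivot columns of their
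reduced row echelon forms, as in the multilevel construction of~\cite{ES09}. We
call the set of blocks with given pivot columns a \emph{cell}. The defect of a
block is the number of its pivots among the last $m$ columns, so it is constant
on each cell. The action of $U$ preserves the position of the first nonzero
entry of every vector, so it preserves each cell.

The non-pivot columns of an echelon form make up a matrix
$X\in\F_q^{k\times m}$. As the block runs through a cell, $X$ runs through a
linear space $L$, namely the matrices supported on a certain Ferrers diagram.
Given $T\in\cT$, let $A_T$ and $B_T$ be the pivot columns and the non-pivot
columns of a generator matrix of $T$. Then $T$ lies in the block given by $X$ if
and only if $A_TX=B_T$.

\begin{lemma}
\label{lm:cell}
For each cell, one can efficiently find a subspace $W\subseteq L$ with
$|W|\leq Q$ such that all cosets of $W$ in $L$ have the same coverage.
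\end{lemma}

\begin{proof}
Consider the functionals $X\mapsto\mathrm{tr}(P^{\top}AX)$ on $L$, where
$A\in\F_q^{t\times k}$ and $P\in\F_q^{t\times m}$. Fewer than $Q$ of them are
nonzero. Suppose that none of the nonzero ones vanishes on all of $W$. Then
$AW=AL$ for every $A$. Consequently, each equation $A_TX=B_T$ has the same
number of solutions in every coset of $W$.

To find $W$, we show that for any set of nonzero functionals one can find an
element of $L$ on which at most a $1/q$ fraction of them vanish. Order the
entries of the diagram, and assign each functional to the last entry on which it
depends. Fix the entries one at a time. Each functional assigned to the current
entry vanishes for exactly one of its $q$ values, and we choose the value that
makes the fewest of them vanish. We then repeat this procedure on the
functionals that have vanished on all elements chosen so far. After at most $tn$
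rounds none remains. Let $W$ be the span of the chosen elements.
\end{proof}

\textbf{Construction I.}
Partition the set of all blocks into \emph{packets} as follows.
\begin{itemize}
\item Each $U$-orbit of generic blocks is a \emph{type}. Its packets are the
$\cA$-orbits that it contains.
\item Each cell of defect greater than $t$ is a \emph{type}. Its packets are the
cosets given by Lemma~\ref{lm:cell}.
\end{itemize}
Let $\cI$ be the set of types, and let $\nu_i$ be the number of packets of type
$i$.

\begin{lemma}
\label{lm:packets}
Construction I has at most $2Q$ types, and every packet has at most $Q$ blocks.
All packets of type $i$ have the same coverage $\psi_i$. The vector $\psi_i$ is
invariant, and $\|\psi_i\|_1\leq Q^2$.
\end{lemma}

\begin{proof}
There are at most $Q$ orbits of generic blocks and at most $2^n\leq Q$ cells.
Packets of one type have equal coverage by Lemma~\ref{lm:cell}, or by
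Lemma~\ref{lm:coset} and the fact that $\cA$ acts freely on generic blocks. Thus
$\nu_i\psi_i$ is the coverage of a set of blocks that is preserved by $U$, and
so $\psi_i$ is invariant. Finally, a block contains at most $Q$ elements of
$\cT$.
\end{proof}

The numbers $\nu_i$ are known powers of $q$, and $\psi_i$ can be computed
efficiently from a single packet. Define a linear map $\Psi$ on $\Z^{\cI}$ by
$\Psi x=\sum_ix_i\psi_i$. Since the packets partition the blocks,
\begin{equation}
\label{eq:total}
\Psi\nu=\lmax\one.
\end{equation}

\subsection{Construction of the switches}
\label{subsec:switches}

A \emph{switch} for type $i$ is a pair of sets of generic blocks whose coverages
differ by $\psi_i$. The next lemma provides switches that stay disjoint under
all translations by $\cG$.

\begin{lemma}
\label{lm:switch}
One can efficiently find pairwise disjoint sets $Y_i^+$ and $Y_i^-$ of generic
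blocks, for $i\in\cI$, such that
\[
\varphi(Y_i^+)-\varphi(Y_i^-)=\psi_i .
\]
Moreover, their union $Y$ has at most $2Q^4$ elements, and no two elements of
$Y$ lie in the same $\cG$-orbit.
\end{lemma}

\begin{proof}
Take one packet of each type and apply Lemma~\ref{lm:generic} to its blocks.
This writes each $\psi_i$ as a sum of at most $Q^2$ terms $\pm\varphi(K)$, where
$K$ is generic and repetitions are allowed. There are at most $2Q^3$ terms in
all. We process them one at a time, and we replace each term by a trade that
uses new $\cG$-orbits.

Let $K$ be the block of the current term, and let $s=9t$. Let
$A\in\F_q^{k\times s}$ and $B\in\F_q^{s\times m}$ have rank $s$. The
action~\eqref{eq:action} with $\pi(x,y)=xA$ and $\iota(z)=(0,zB)$ lets
$g\in\F_q^{s\times s}$ act as $AgB\in U$. By~\eqref{eq:trade}, $\varphi(K)$ is a
signed sum of the coverages of the generic blocks $(AgB)K$ with $g\in\Gamma_s$.
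Since $|\Gamma_s|\leq Q$, the whole process uses at most $2Q^4$ blocks.

We make the following observation. Suppose that $y,y'\in U$ have rank at most
$9t$, and that $yK$ and $y'K$ lie in the same $\cG$-orbit. Then
$y-y'-u\in\Stab(K)$ for some $u\in\cG$. By~\eqref{eq:stab}, the rank of $u$ is
at most $9t+9t+2t=20t$. Hence $u=0$, and $y-y'\in\Stab(K)$.

For distinct $g,g'\in\Gamma_s$, the matrix $A(g-g')B$ has rank at least $8t$, so
it is not in $\Stab(K)$. By the observation, the blocks of the trade lie in
distinct $\cG$-orbits for every choice of $A$ and $B$.

It remains to avoid the orbits used by earlier terms, of which there are at most
$2Q^4$. By the observation and~\eqref{eq:stab}, at most $2Q^5$ matrices $y$ of
rank at most $9t$ send $K$ into one of them. Choose $A$ and $B$ independently
and uniformly among the matrices of rank $s$. If $g\in\Gamma_s$ has rank $\rho$,
then $8t\leq\rho\leq9t$, and $AgB$ is uniform among the $k\times m$ matrices of
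rank $\rho$. By~\eqref{eq:range}, the number of these matrices is
\[
\gb k\rho\prod_{i=0}^{\rho-1}(q^m-q^i)\ \geq\ \tfrac14\,q^{\rho(n-\rho)}
\ \geq\ \tfrac14\,q^{8t(n-9t)}\ \geq\ \tfrac14\,Q^{6.9}.
\]
The probability that some block of the trade falls in a used orbit is therefore
at most $Q\cdot2Q^5\cdot4Q^{-6.9}<1$. So a suitable pair $(A,B)$ exists.

There are at most $Q^9$ pairs, and we take the first suitable one. Each pair can
be tested efficiently, because the condition $uK'=K''$ is a system of linear
equations in $u\in\cG$. At the end, we place the blocks obtained from $\psi_i$
in $Y_i^+$ or $Y_i^-$ according to their signs.
\end{proof}

\section{Construction of Large Sets}
\label{sec:large}

We now distribute the packets among the designs. We first show that the error
caused by rounding is a small integer combination of the vectors $\psi_i$. We
then remove this error with the switches.

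\subsection{Rounding}
\label{subsec:rounding}

For $0\leq\sigma\leq\lmax$, let
$F(\sigma)=\lfloor\sigma\nu/\lmax\rfloor\in\Z^{\cI}$, where the floor is taken
in each coordinate. Let $\Delta=5Q^6$.

\begin{lemma}
\label{lm:round}
For every multiple $\sigma$ of $\lmin$ with $0\leq\sigma\leq\lmax$, one can
efficiently compute a vector $e(\sigma)\in\Z^{\cI}$ such that
\[
\Psi\bigl(F(\sigma)+e(\sigma)\bigr)=\sigma\one,\qquad
\|e(\sigma)\|_\infty\leq\Delta,\qquad e(0)=e(\lmax)=0 .
\]
\end{lemma}

\begin{proof}
For a signed set $E$ of generic blocks, let $\bar E\in\Z^{\cI}$ record the sum
of the coefficients of $E$ on each type. The $\cA$-orbit of a generic block is a
packet, so $\Psi\bar E=\sum_{g\in\cA}g\varphi(E)$. In particular,
\begin{equation}
\label{eq:avg}
\Psi\bar E=|\cA|\,\varphi(E)\qquad\text{if $\varphi(E)$ is invariant.}
\end{equation}

\emph{Step 1: an integer solution.}
By Theorem~\ref{thm:signed} and Lemma~\ref{lm:generic}, $\lmin\one$ is the
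coverage of a signed set of generic blocks. By~\eqref{eq:avg}, the lattice
$\Psi(\Z^{\cI})$ contains $|\cA|\lmin\one$. By~\eqref{eq:total}, it also
contains $(\lmax/\lmin)\lmin\one$. Now $|\cA|$ is a power of $q$ and $\lmax$ is
coprime to $q$. Hence there is $z\in\Z^{\cI}$ with $\Psi z=\lmin\one$. This
system has at most $Q$ equations, at most $2Q$ unknowns, and entries of size at
most $Q$. We can therefore find $z$ efficiently by the algorithm of Kannan and
Bachem~\cite{KB79}.

\emph{Step 2: short vectors in the kernel.}
Apply Lemma~\ref{lm:generic} to the blocks of the signed set $D_T$ of
Lemma~\ref{lm:decode}. This gives a signed set $E_T$ of generic blocks with
$\varphi(E_T)=M\delta_T$ and $\|E_T\|\leq Q^3$. Define the linear map
$Rv=\sum_Tv_T\bar E_T$, and put $M'=M|\cA|\leq Q^3$. By~\eqref{eq:avg}, we have
$\Psi Rv=M'v$ for every invariant $v$. Let $\epsilon_i$ be the unit vector at
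$i\in\cI$, and define
\[
\kappa_i=M'\epsilon_i-R\psi_i\in\Z^{\cI}.
\]
Then $\Psi\kappa_i=0$, and $\|\kappa_i\|_\infty\leq Q^3+Q^3Q^2\leq2Q^5$.
Moreover, every rational vector $u$ with $\Psi u=0$ satisfies
\begin{equation}
\label{eq:kernel}
\sum_iu_i\kappa_i=M'u-R\Psi u=M'u .
\end{equation}

\emph{Step 3: reduction of the solution.}
Let $u=\nu/\lmax-z/\lmin$, so that $\Psi u=0$. The vector
\[
Z=\frac{\sigma}{\lmin}\,z+\sum_i\Bigl\lfloor\frac{\sigma u_i}{M'}\Bigr\rfloor\kappa_i
\]
has integer entries and satisfies $\Psi Z=\sigma\one$. By~\eqref{eq:kernel},
\[
\frac{\sigma\nu}{\lmax}-Z=\sum_i\Bigl(\frac{\sigma u_i}{M'}
-\Bigl\lfloor\frac{\sigma u_i}{M'}\Bigr\rfloor\Bigr)\kappa_i .
\]
The entries of the right-hand side have absolute value at most
$2Q\cdot2Q^5=4Q^6$. For $0<\sigma<\lmax$, we take $e(\sigma)=Z-F(\sigma)$. At
the two endpoints we may take $e(\sigma)=0$, since $F(0)=0$ and $F(\lmax)=\nu$.
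\end{proof}

\subsection{Partition into designs}
\label{subsec:main}

The code $\cB$ has $N^*=q^{(h-33t)w}$ cosets in $\cG$. By~\eqref{eq:hyp}, for
every $c$,
\begin{equation}
\label{eq:room}
\lambda_cN^*\geq q^{km+33th}\geq\lmax .
\end{equation}
Summing over $c$ gives $N\leq N^*$. Fix distinct cosets $\cB_1,\ldots,\cB_N$ of
$\cB$ in $\cG$, and fix an ordering of each of them. Subscripts of the $\cB_c$
and of the classes $\cD_c$ below are read modulo $N$. Let
$Y^{+}=\bigcup_iY_i^{+}$ and $Y^{-}=\bigcup_iY_i^{-}$.

\textbf{Construction II.}
Form classes $\cD_1,\ldots,\cD_N$ of blocks in three steps.
\begin{enumerate}
\item \emph{Reservation.} For each $c$ and each $g\in\cB_c$, put the blocks of
$gY^-$ in $\cD_c$ and the blocks of $gY^+$ in $\cD_{c+1}$.
\item \emph{Distribution.} Add the remaining packets to the classes so that
$\cD_c$ holds $F_i(\sigma_c)-F_i(\sigma_{c-1})$ packets of type $i$ in total,
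for every $i\in\cI$.
\item \emph{Switching.} For each $c$ and each $i\in\cI$, let
$f_{c,i}=e_i(\sigma_c)+\Delta$. For each of the first $f_{c,i}$ elements $g$ of
$\cB_c$, move $gY_i^+$ from $\cD_{c+1}$ to $\cD_c$, and move $gY_i^-$ from
$\cD_c$ to $\cD_{c+1}$.
\end{enumerate}

\begin{lemma}
\label{lm:valid}
All three steps of Construction II can be carried out, and the resulting classes
partition the set of blocks.
\end{lemma}

\begin{proof}
The group $\cG$ acts freely on generic blocks, and the elements of $Y$ lie in
distinct $\cG$-orbits. Hence the blocks $gK$ with $g\in\cG$ and $K\in Y$ are all
distinct, and Step~1 assigns no block twice.

For $K\in Y$, the set $\cB_cK$ is a union of $|\cB|/|\cA|$ packets of the type
of $K$. So after Step~1 every class holds the same number $r_i$ of whole packets
of type $i$. Namely, $r_i$ is $|\cB|/|\cA|$ times the number of elements of $Y$
of type $i$. The set $\cG Y$ contains $N^*r_i$ packets of type $i$, and thus
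$\nu_i\geq N^*r_i$. By~\eqref{eq:room},
\[
F_i(\sigma_c)-F_i(\sigma_{c-1})\ \geq\
\lfloor\lambda_c\nu_i/\lmax\rfloor\ \geq\ r_i .
\]
The left-hand sides sum to $\nu_i$ over $c$. Therefore Step~2 is possible, and
it uses every packet.

Finally, $0\leq f_{c,i}\leq2\Delta=10Q^6\leq|\cB|$. The sets moved in Step~3 are
pairwise disjoint, and Step~1 placed each of them in the class from which it is
moved.
\end{proof}

We can now prove the main result.

\begin{theorem}
\label{thm:main}
Let $q$ be a prime power and let $1\leq t<k<n$. Let
$\lambda_1,\ldots,\lambda_N$, with $N\geq2$, be admissible integers, each at
least $q^{33tn}$, whose sum is $\gb{n-t}{k-t}$. Then Construction II partitions
the $k$-dimensional subspaces of $\F_q^n$ into sets $\cD_1,\ldots,\cD_N$, where
$\cD_c$ is a $t$-$(n,k,\lambda_c)_q$ design. There are deterministic algorithms
that list $\cD_c$ in time $\lambda_cq^{O(tn)}$, and that locate any given block
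in time $q^{O(tn)}$.
\end{theorem}

\begin{proof}
After Step~2, the coverage of $\cD_c$ is
$\Psi\bigl(F(\sigma_c)-F(\sigma_{c-1})\bigr)$. Since $\psi_i$ is invariant,
\[
\varphi(gY_i^+)-\varphi(gY_i^-)=g\psi_i=\psi_i\qquad\text{for every }g\in\cG .
\]
So each move in Step~3 adds $\psi_i$ to the coverage of $\cD_c$ and subtracts it
from the coverage of $\cD_{c+1}$. The total change in the coverage of $\cD_c$ is
\[
\sum_i(f_{c,i}-f_{c-1,i})\psi_i=\Psi\bigl(e(\sigma_c)-e(\sigma_{c-1})\bigr).
\]
This also holds for $c=1$, with $f_{0,i}=f_{N,i}$, because
$e(\sigma_0)=e(\sigma_N)=0$. By Lemma~\ref{lm:round}, the final coverage of
$\cD_c$ is $\sigma_c\one-\sigma_{c-1}\one=\lambda_c\one$. Together with
Lemma~\ref{lm:valid}, this proves the first statement.

For the algorithms, we first compute the types, the switches and the vectors $z$
and $\kappa_i$. This is efficient, and so is the construction of the fields
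needed for the MRD codes, by exhaustive search. We then number the packets of
each type.
\begin{itemize}
\item Case 1: The type is a cell. Number the cosets of $W$ by their coordinates
in a complement of $W$ in $L$, read as integers in base $q$.
\item Case 2: The type is an orbit of generic blocks. It consists of at most
$|U|/|\cG|\leq Q^{20}$ orbits of $\cG$. Choose a representative $K_0$ of each,
taking the element of $Y$ if the orbit contains one. Choose a basis of $\cG$
that begins with a basis of $\cA$ and continues to a basis of $\cB$. Identify
$g\in\cG$ with the integer whose digits in base $q$, starting from the lowest,
are the coordinates of $g$. The cosets of $\cA$ and of $\cB$ are then intervals,
and we let $\cB_c$ be the $c$th coset of $\cB$. The packets in $\cG K_0$ are
numbered by the cosets of $\cA$. The reserved ones form an initial interval,
which is empty if $K_0\notin Y$.
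\end{itemize}
In either case, the unreserved packets of a type form at most $Q^{20}$
intervals. By linear algebra, we can pass efficiently between an unreserved
packet and its position among these intervals. In Step~2, we give $\cD_c$ the
unreserved packets of type $i$ whose positions are greater than
$F_i(\sigma_{c-1})-(c-1)r_i$ and at most $F_i(\sigma_c)-cr_i$.

To list $\cD_c$, enumerate its unreserved packets and the blocks $gK$ with
$K\in Y$ and $g\in\cB_{c-1}\cup\cB_c$. Keep those that end up in $\cD_c$ after
Step~3. Since $|\cD_c|\leq\lambda_cQ$, this takes time $\lambda_cQ^{O(1)}$.

To locate a block, first find its packet. If the packet is unreserved, find $c$
by binary search on the nondecreasing sequence $F_i(\sigma_c)-cr_i$. This takes
$O(\log N)=O(n^2\log q)$ steps. Otherwise the block has the form $gK_0$, with
$K_0\in Y_i^+\cup Y_i^-$ and $g\in\cB_c$. Comparing the position of $g$ in
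$\cB_c$ with $f_{c,i}$ shows whether the block was moved in Step~3.
\end{proof}

Taking all the indices equal gives large sets.

\begin{corollary}
\label{cor:large}
Let $\lambda$ be an admissible proper divisor of $\gb{n-t}{k-t}$ with
$\lambda\geq q^{33tn}$. Then Construction II gives a large set of
$t$-$(n,k,\lambda)_q$ designs, with the listing and locating algorithms of
Theorem~\ref{thm:main}.
\end{corollary}

\begin{remark}
Taking $N=2$ instead, we obtain an explicit design without repeated blocks for
every admissible index $\lambda$ with
$q^{33tn}\leq\lambda\leq\lmax-q^{33tn}$.
\end{remark}

\begin{example}
Let $q=2$, $t=3$, $k=217$ and $n=434$. The number $n-t=431$ is prime. For
$0\leq i\leq3$, the polynomial $(x^{431}-1)/(x-1)$ divides $\gb{n-i}{k-i}$,
regarded as a polynomial in $x=q$. So $N=2^{431}-1$ divides these four numbers.
Since $\lmax\gb{n-i}{t-i}=\gb{n-i}{k-i}\gb{k-i}{t-i}$, the index
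$\lambda=\lmax/N$ is admissible. Moreover,
$\lambda\geq2^{214\cdot217-431}=2^{46007}$, while $q^{33tn}=2^{42966}$. Hence
Construction II partitions the $217$-dimensional subspaces of $\F_2^{434}$ into
$2^{431}-1$ designs of strength $3$ and equal index.
\end{example}

\subsection{Optimality of Construction II}
\label{subsec:optimal}

We finally show that the hypothesis of Corollary~\ref{cor:large} can be met with
small designs for every $q$ and $t$.

\begin{corollary}
\label{cor:small}
Let $q$ be a prime power, let $t\geq1$, and let $\min\{k,n-k\}\geq70t$. Then
there is a large set of $t$-$(n,k,\lambda)_q$ designs, for some $\lambda$, in
which every design has fewer than $q^{35tn}$ blocks. Listing a design and
locating a block both take deterministic time $q^{O(tn)}$.
\end{corollary}

\begin{proof}
We have $(k-t)m\geq hn/2-tn\geq34tn$, and hence $\lmax\geq q^{34tn}$. Every
prime factor of $\lmax$ divides $q^j-1$ for some $j\leq n$. So it is less than
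$q^n$ and can be found by trial division. Start from $\lmin<q^{tk}$, and
multiply by the prime factors of $\lmax/\lmin$, with multiplicity, until the
product is at least $q^{33tn}$. The result is an admissible divisor $\lambda$ of
$\lmax$ with $q^{33tn}\leq\lambda<q^{34tn}\leq\lmax$. Now apply
Corollary~\ref{cor:large}. Each design has at most $\lambda|\cT|<q^{35tn}$
blocks.
\end{proof}

Every design of positive index has at least $\gb nt/\gb kt\geq q^{t(n-k)}$
blocks. For $k\leq n/2$ this is at least $q^{tn/2}$. In this range, both the
size of the designs in Corollary~\ref{cor:small} and the time needed to list one
of them are optimal up to the constant in the exponent.

\section{Conclusion and Future Research}
\label{sec:conclusion}

We have constructed large sets of subspace designs of every strength over every
finite field, for all indices $\lambda\geq q^{33tn}$ permitted by the
divisibility conditions. MRD codes play three roles in the construction. A code
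of low rate splits the generic blocks into interchangeable packets. Square codes
supply the trades from which the switches are built. A code of high rate
produces disjoint copies of the switches, enough for every design.

The following questions remain open.
\begin{enumerate}
\item Can the design that contains a given block be found in time polynomial in
$n$ and $\log q$?
\item How far can the constant $33$ be reduced? In particular, is there an
explicit large set with $k=t+1$ for every $t$ and $q$, as in Teirlinck's
theorem?
\item Can the same method partition the totally isotropic subspaces of a finite
classical polar space into designs?
\end{enumerate}

\end{document}
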